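\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{defn*}{Definition}

\newcommand{\pr}{\operatorname{Prob}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title{Strongly proximal models of Poisson boundaries}
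\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which non-singular actions of a countable group can be realized on a minimal strongly proximal compact metrizable space. In particular, every Poisson boundary of a $C^*$-simple group is a topological boundary, and among icc groups this property characterizes $C^*$-simplicity.
\end{abstract}

\maketitle

\section{Introduction}

Furstenberg \cite{Fur63, Fur73} attached two kinds of boundaries to a group. The Poisson boundary of a random walk is a measure space, which represents the bounded harmonic functions. A topological boundary is a compact space on which the group acts minimally and strongly proximally. For Brownian motion on a symmetric space of non-compact type, the flag variety plays both roles.

For a general countable group $\Gamma$ the Poisson boundary comes with no topology, and the basic problem in comparing the two theories is whether it can be given one that makes it a topological boundary. The purpose of this paper is to solve this problem.

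\begin{defn*}
A \emph{boundary model} of a non-singular action $\Gamma\acts(B,\nu)$ is a metrizable topological boundary $Y$ of $\Gamma$ that carries a probability measure $\eta$ such that $(Y,\eta)$ and $(B,\nu)$ are isomorphic as measurable $\Gamma$-spaces.
\end{defn*}

Boundary models of Poisson boundaries have mostly been found by identifying the Poisson boundary with a geometric one, under entropy or moment conditions on the random walk (see e.g.\ \cite{Kai00}). Such conditions cannot simply be dropped: Chawla and Frisch \cite{CF} constructed a random walk on the free group $\mathbb F_2$ whose Poisson boundary is strictly larger than the Gromov boundary. On the abstract side, Hartman and Kalantar \cite[Theorem 3.11]{HK} proved that if a measurable boundary has a uniquely stationary compact model, then it has a boundary model; see also \cite{Oza, HK2} for a related uniqueness hypothesis that suffices for Zimmer-amenable actions. We make no assumption of either kind.

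Recall that $\Gamma$ is \emph{$C^*$-simple} if its reduced $C^*$-algebra is simple.

\begin{thm*}[Corollary~\ref{cor:simple}]
Let $\Gamma$ be a countable $C^*$-simple group. Then for every generating $\mu\in\pr(\Gamma)$ the Poisson boundary of $(\Gamma,\mu)$ has a boundary model.
\end{thm*}

To our knowledge this is new already for $\mathbb F_2$. For arbitrary groups there is an evident obstruction. Every topological boundary is a factor of the Furstenberg boundary $\partial_F\Gamma$, so each of its points is fixed by the stabilizer of some point of $\partial_F\Gamma$. We show that there is no other obstruction.

\begin{thm*}[Theorem~\ref{thm:poisson}]
Let $\Gamma$ be a countable group and let $\mu\in\pr(\Gamma)$ be generating. The Poisson boundary of $(\Gamma,\mu)$ has a boundary model if and only if the stabilizer of almost every one of its points contains the stabilizer of a point of $\partial_F\Gamma$.
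\end{thm*}

Together with a construction of Erschler and Kaimanovich \cite{EK}, this identifies the groups for which the answer is always positive.

\begin{thm*}[Theorem~\ref{thm:characterization}]
The Poisson boundaries of all generating measures on a countable group $\Gamma$ have boundary models if and only if the quotient of $\Gamma$ by its hyper-FC-center is $C^*$-simple.
\end{thm*}

Following its description by topological boundaries \cite{KK, BKKO}, $C^*$-simplicity has been characterized by a property of \emph{some} random walk \cite[Theorem 5.2]{HK}, and by a property of a \emph{generic} random walk \cite{Alp}. Both properties can fail for particular random walks on $C^*$-simple groups \cite{CGS}. For icc groups, the theorem above is a characterization by a property of \emph{every} random walk.

These results are instances of a realization theorem for general non-singular actions. Minimal models of free measure preserving actions were constructed by Weiss \cite{Wei} and Zucker \cite{Zuc}, and recently Hartman and Zimhoni \cite{HZ} proved that every essentially free non-singular action of an infinite countable group has a minimal model. In contrast to minimality, strong proximality does restrict the measurable action; for instance, it excludes invariant probability measures. The exact restriction is the following. Call a set $A$ \emph{$E$-wandering} if $gA\cap A=\emptyset$ for all $g\in E$, and \emph{$\ep$-large} if some convex combination of translates of $\one_A$ is at least $1-\ep$ almost everywhere.

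\begin{thm*}[Theorem~\ref{thm:criterion}]
A non-trivial non-singular action of a countable group $\Gamma$ has a boundary model if and only if every finite set $E\subset\Gamma$ that has a wandering set of positive measure has $\ep$-large wandering sets for all $\ep>0$.
\end{thm*}

Hartman and Zimhoni also obtain a common minimal model for all essentially free $\mu$-stationary actions. For amenable actions of $C^*$-simple groups we obtain a common model that is strongly proximal as well, and we need no freeness assumption.

\begin{thm*}[Theorem~\ref{thm:universal}]
Let $\Gamma$ be a non-trivial countable $C^*$-simple group and let $\mu\in\pr(\Gamma)$ be generating. There is a boundary action of $\Gamma$ on the Hilbert cube that is a model of every Zimmer-amenable $\mu$-stationary action.
\end{thm*}

We deduce two further results. Every amenable subgroup of a $C^*$-simple group is the stabilizer of a point in a metrizable boundary (Corollary~\ref{cor:stabilizers}). The Furstenberg boundary of a non-amenable group is not uniquely stationary for any generating measure (Corollary~\ref{cor:nonunique}). Our models are produced by Baire category, and we do not claim that they are uniquely stationary.

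Let us describe the proof. Every compact metrizable $\Gamma$-space $X$ carries a stationary measure, whose conditional measures map the Poisson boundary to $\pr(X)$. These need not be Dirac measures, so in general there is no map to $X$. However, if $X$ is a topological boundary and $U\subset X$ is a small open set, then the points whose conditional measure is mostly concentrated in $U$ form a wandering set that has small measure and yet is large. On a tower over this set we overwrite a given model by one of its own configurations, which makes that configuration attract every probability measure. Overwriting on small towers is the method of Furstenberg and Weiss \cite{FW, Wei}, and generic constructions of proximal actions appear in \cite{FTV, GTWZ}. To repeat the step without destroying the earlier ones, we work with convex models and pass from the old configuration to the new one by a slow affine interpolation.

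Section 2 collects the background, and Section 3 produces large wandering sets. Section 4 contains the construction and the general criterion. We treat Poisson boundaries in Section 5 and give the remaining applications in Section 6.

\section{Preliminaries}

In what follows $\Gamma$ is a countable discrete group, and $\Gamma_x$ is the stabilizer of a point $x$. The space $\Sub(\Gamma)\subset\{0,1\}^\Gamma$ of subgroups is compact, and $\Gamma$ acts on it by conjugation. We regard the trivial group as icc and $C^*$-simple.

\subsection{Topological boundaries}
A compact $\Gamma$-space $X$ is a \emph{(topological) boundary} if the weak* closure of the orbit of every $\eta\in\pr(X)$ contains all Dirac measures. A boundary with more than one point is minimal and has no invariant probability measure. Hence it is infinite and has no isolated points. Every boundary is a factor of the \emph{Furstenberg boundary} $\partial_F\Gamma$, which is a single point exactly when $\Gamma$ is amenable \cite{Fur73, Gla}. We use the following facts.

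\begin{enumerate}
\item[(B1)] Amenable normal subgroups act trivially on every boundary \cite{Fum}.
\item[(B2)] For each $g\in\Gamma$ the set $\fix(g)\subset\partial_F\Gamma$ is clopen \cite{BKKO}.
\item[(B3)] $\Gamma$ is $C^*$-simple if and only if it acts freely on $\partial_F\Gamma$ \cite{KK, BKKO}.
\end{enumerate}

By (B2) the map $z\mapsto\Gamma_z$ is continuous, so
\[
\cA_\Gamma=\{\Gamma_z : z\in\partial_F\Gamma\}
\]
is a minimal closed invariant subset of $\Sub(\Gamma)$ (see \cite[Proposition 2.21]{LBMB}).

\begin{lem}\label{lem:metrizable}
There is a metrizable boundary $X_\Gamma$ whose set of point stabilizers is $\cA_\Gamma$. It has more than one point if $\Gamma$ is non-amenable.
\end{lem}

\begin{proof}
For $g\in\Gamma$ the complement of $\fix(g)$ in $\partial_F\Gamma$ is compact. So there are finitely many continuous functions such that every $z\notin\fix(g)$ is separated from $gz$ by one of them. Let $X_\Gamma$ be the spectrum of the unital invariant $C^*$-algebra generated by these functions, for all $g$. It is a metrizable factor of $\partial_F\Gamma$, and the factor map preserves stabilizers. If $X_\Gamma$ is a point, then $\Gamma$ acts trivially on $\partial_F\Gamma$, and so $\Gamma$ is amenable.
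\end{proof}

\subsection{Non-singular actions and Poisson boundaries}\label{sec:poisson-prelim}
All measurable actions are non-singular Borel actions on standard Borel probability spaces, and we discard invariant null sets when convenient. Such an action is \emph{trivial} if almost every point is fixed by $\Gamma$.

A measure $\mu\in\pr(\Gamma)$ is \emph{generating} if its support generates $\Gamma$ as a semigroup. A probability measure $\eta$ on a $\Gamma$-space is \emph{$\mu$-stationary} if $\sum_g\mu(g)\,g\eta=\eta$. We write $(\Pi_\mu,\nu_\mu)$ for the Poisson boundary, which is an ergodic $\mu$-stationary action. Every compact metrizable $\Gamma$-space $X$ carries a $\mu$-stationary measure $\eta$. The limit $\lim_n\omega_n\eta$ exists along almost every path $(\omega_n)$ of the random walk, and it defines an equivariant measurable map $\Pi_\mu\to\pr(X)$ \cite{Fur73}. More generally, every Zimmer-amenable action admits an equivariant measurable map to $\pr(X)$ \cite{Zim}. This is the only property of amenable actions that we need.

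The \emph{hyper-FC-center} of $\Gamma$ is the smallest normal subgroup with icc quotient. It is amenable.

\begin{thm}[{\cite[Section 5]{EK}}]\label{thm:EK}
Let $N$ be the hyper-FC-center of $\Gamma$. Then $N$ acts trivially on $\Pi_\mu$ for every generating $\mu$. Moreover, there is a symmetric generating $\mu$ of finite entropy such that the stabilizer of almost every point of $\Pi_\mu$ equals $N$.
\end{thm}

\subsection{Families of measures}
To obtain common models we allow several measures at once. Let $B$ be a standard Borel $\Gamma$-space. A non-empty set $\cM\subset\pr(B)$ is \emph{uniformly non-singular} if for all $g\in\Gamma$ and $\ep>0$ there is $\delta>0$ such that $\nu(A)<\delta$ implies $\nu(gA)<\ep$, for all $\nu\in\cM$ and all Borel sets $A$. In this setting ``almost everywhere'' means outside a Borel set that is null for every $\nu\in\cM$. Such a set is contained in an invariant one.

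A single non-singular measure is an example, and the only one needed in Section 5. Any non-empty set of $\mu$-stationary measures, for a generating $\mu$, is another, since these satisfy $\nu(A)\geq\mu^n(g^{-1})\,\nu(gA)$ for all $n$.

\section{Large wandering sets}

We now explain how a map into the measures on a boundary yields the sets on which our construction is based. Fix a standard Borel $\Gamma$-space $B$ and a uniformly non-singular $\cM\subset\pr(B)$.

\begin{defn}
For $E\subset\Gamma$, a subset $A$ of a $\Gamma$-space is \emph{$E$-wandering} if $gA\cap A=\emptyset$ for all $g\in E$. A Borel set $A\subset B$ is \emph{$\ep$-large} if there is a finitely supported $p\in\pr(\Gamma)$ such that
\begin{equation}\label{eq:large}
\sum_{g}p(g)\,\one_A(gb)\geq1-\ep\qquad\text{for almost every } b\in B.
\end{equation}
\end{defn}

Translates of $\ep$-large sets are $\ep$-large. Large sets are a measurable version of the strongly completely syndetic sets of \cite{KRS}. The next lemma is well known.

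\begin{lem}\label{lem:averaging}
Let $X$ be a boundary, and let $u\colon X\to[0,1]$ be continuous with $\max u=1$. For every $\ep>0$ there is a finitely supported $p\in\pr(\Gamma)$ such that $\sum_gp(g)u(gx)>1-\ep$ for all $x\in X$.
\end{lem}

\begin{proof}
Otherwise the convex hull of the translates of $u$ is disjoint from the open convex set $\{v\in C(X,\mathbb R): v>1-\ep\}$. A separating functional is bounded below on the latter set, hence positive. After normalization it is a measure $\eta\in\pr(X)$ with $\int u\,d(g\eta)\leq1-\ep$ for all $g$. This is impossible, because the orbit of $\eta$ accumulates at a Dirac measure $\delta_x$ with $u(x)=1$.
\end{proof}

Let $X$ be a boundary, and let $\beta\colon B\to\pr(X)$ be equivariant and measurable, in the sense that $b\mapsto\beta_b(u)=\int u\,d\beta_b$ is Borel for each $u\in C(X)$. For $\nu\in\cM$ put $\eta_\nu=\int\beta_b\,d\nu(b)\in\pr(X)$.

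\begin{prop}\label{prop:threshold}
Let $U\subset X$ be a non-empty $E$-wandering open set. Then there is an $E$-wandering Borel set $A\subset B$ that is $\ep$-large for every $\ep>0$ and satisfies $\nu(A)\leq2\eta_\nu(U)$ for all $\nu\in\cM$.
\end{prop}

\begin{proof}
Choose a continuous $u$ with $0\leq u\leq\one_U$ and $\max u=1$, and set
\[
A=\{b\in B:\beta_b(u)>1/2\}.
\]
The bound on $\nu(A)$ is Markov's inequality. If $b$ and $gb$ both lie in $A$, then $\beta_b$ gives mass more than $1/2$ to each of $U$ and $g^{-1}U$, so $g\notin E$. Finally, take $p$ from Lemma~\ref{lem:averaging} for $\ep/2$. Since $1-\one_A(b)\leq2(1-\beta_b(u))$, we get for every $b\in B$
\[
\sum_gp(g)\bigl(1-\one_A(gb)\bigr)\leq2\int_X\Bigl(1-\sum_gp(g)u(gx)\Bigr)\,d\beta_b(x)\leq\ep.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:small}
Suppose that $X$ has more than one point and that $\eta_\nu$ does not depend on $\nu\in\cM$. Let $x\in X$, let $E\subset\Gamma\setminus\Gamma_x$ be finite, and let $\ep>0$. Then there is an $E$-wandering $\ep$-large set $A\subset B$ with $\sup_{\nu\in\cM}\nu(A)<\ep$.
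\end{cor}

\begin{proof}
The point $x$ has an $E$-wandering open neighborhood. As $X$ has no isolated points, this neighborhood contains arbitrarily many disjoint non-empty open sets. Apply Proposition~\ref{prop:threshold} to one of $\eta_\nu$-measure less than $\ep/2$.
\end{proof}

\section{Construction of boundary models}

This section is devoted to the following theorem, from which all our existence results are derived.

\begin{thm}\label{thm:construction}
Let $B$ be a standard Borel $\Gamma$-space, let $\cM\subset\pr(B)$ be uniformly non-singular, and let $\cS\subset\Sub(\Gamma)$ be closed and invariant. Assume that:
\begin{enumerate}
\item[(a)] for almost every $b\in B$, the stabilizer $\Gamma_b$ contains a member of $\cS$;
\item[(b)] for every $H\in\cS$, every finite $E\subset\Gamma\setminus H$ and every $\ep>0$, there is an $E$-wandering $\ep$-large set $A\subset B$ with $\sup_{\nu\in\cM}\nu(A)<\ep$.
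\end{enumerate}
Then there is an affine action of $\Gamma$ on a compact convex metrizable set $C$ such that
\[
Y=\{c\in C: c\text{ is fixed by some }H\in\cS\}
\]
is a boundary, and there is an equivariant Borel injection of an invariant conull subset of $B$ into $Y$. In particular, $Y$ is a boundary model of $(B,\nu)$ for every $\nu\in\cM$.
\end{thm}

We keep $B$, $\cM$ and $\cS$ fixed until the end of the proof.

\subsection{The space of convex models}\label{sec:space}
Let $Q=[0,1]^{\mathbb N}$, with the metric $d(q,q')=\sum_{n\geq1}2^{-n}|q_n-q'_n|$. Let $Z=Q^\Gamma$, with the affine action $(gz)(h)=z(hg)$. Choose numbers $w_h>0$ with $\sum_{h\in\Gamma}w_h=1$, and metrize $Z$ by
\[
D(z,z')=\sum_{h\in\Gamma}w_h\,d\bigl(z(h),z'(h)\bigr).
\]
Both $d$ and $D$ are bounded by $1$ and are induced by norms. In particular, they are jointly convex.

Let $Z_\cS$ be the set of points of $Z$ that are fixed by some member of $\cS$. It is invariant. It is also closed: if $z_n\to z$ and $H_n\in\cS$ fixes $z_n$, then any cluster point of $(H_n)$ fixes $z$.

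A Borel map $f\colon B\to Q$ defines an equivariant Borel map
\[
\varphi_f\colon B\to Z,\qquad\varphi_f(b)(h)=f(hb).
\]
We identify maps that agree almost everywhere, and put
\[
\rho(f,f')=\sup_{\nu\in\cM}\int_Bd\bigl(f(b),f'(b)\bigr)\,d\nu(b).
\]
If $\sum_n\rho(f_n,f_{n+1})<\infty$, then $(f_n)$ converges almost everywhere, and it converges in $\rho$ to the same limit. So $\rho$ is a complete metric, and every $\rho$-convergent sequence has an almost everywhere convergent subsequence.

Let $\cP$ be the set of pairs $(C,f)$, where $C\subset Z$ is non-empty, compact, convex and invariant, and $f\colon B\to Q$ is a Borel map with $\varphi_f(b)\in C$ for almost every $b$. It is non-empty, as we may take $C=Z$. We equip $\cP$ with the sum of the Hausdorff metric $D_{\mathrm H}$ and $\rho$.

\begin{lem}\label{lem:complete}
The metric space $\cP$ is complete.
\end{lem}

\begin{proof}
Let $(C_n,f_n)$ be a Cauchy sequence, with limits $C$ and $f$ in the two coordinates. The set $C$ is convex and invariant. After passing to a subsequence, $f_n\to f$ pointwise on an invariant conull set. Hence $\varphi_f(b)=\lim_n\varphi_{f_n}(b)\in C$ for almost every $b$.
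\end{proof}

\subsection{Creating attracting points}

\begin{defn}
A point $z\in Z$ is \emph{$\ep$-attracting} for a non-empty compact set $C\subset Z$ if there is a finitely supported $p\in\pr(\Gamma)$ with
\[
\max_{c\in C}\sum_gp(g)\,D(gc,z)<\ep.
\]
\end{defn}

For fixed $z$ and $\ep$ this is an open condition on $C$. The following lemma is the main step of the proof.

\begin{lem}\label{lem:key}
Let $(C,f)\in\cP$, $k\in C\cap Z_\cS$ and $0<\ep<1$. Then there is $(C',f')\in\cP$ with $D_{\mathrm H}(C,C')\leq2\ep$ and $\rho(f,f')\leq\ep$, such that $k$ is $3\ep$-attracting for $C'$.
\end{lem}

\begin{proof}
Let $H\in\cS$ fix $k$. Choose a finite symmetric set $F\ni e$ with $\sum_{h\notin F}w_h<\ep$ and an integer $m\geq1/\ep$, and put $L=F^{m+1}$. By (b) and uniform non-singularity there is an $\ep$-large set $A$ that is $(L^{-1}L\setminus H)$-wandering and satisfies $\nu(LA)\leq\ep$ for all $\nu\in\cM$. Let $p$ be as in \eqref{eq:large}. Let $B_0$ be an invariant conull Borel set on which \eqref{eq:large} holds and on which $\varphi_f$ takes values in $C$.

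Define $\kappa\colon B\to Q$ by
\[
\kappa(b)=k(s)\quad\text{if } b\in sA,\ s\in L,
\]
and by $\kappa=0$ outside $LA$. This is well defined: if $sA\cap tA\neq\emptyset$ with $s,t\in L$, then $t^{-1}s\in H$, and so $k(s)=(t^{-1}s\,k)(t)=k(t)$. Define also
\[
\lambda=\frac1m\sum_{n=1}^m\one_{F^nA}.
\]
Then $\lambda=1$ on $FA$, and $\lambda=0$ outside $F^mA$. For $h\in F$, both $h$ and $h^{-1}$ map $F^nA$ into $F^{n+1}A$. Therefore
\begin{equation}\label{eq:slow}
|\lambda(hb)-\lambda(b)|\leq1/m\leq\ep\qquad(h\in F,\ b\in B).
\end{equation}
For $b\in B_0$ and $c\in C$ define $T(b,c)\in Z$ by
\[
T(b,c)(h)=\bigl(1-\lambda(hb)\bigr)\,c(h)+\lambda(hb)\,\kappa(hb).
\]
We have $gT(b,c)=T(gb,gc)$, so the closed convex hull $C'$ of all the points $T(b,c)$ is invariant. Put $f'=(1-\lambda)f+\lambda\kappa$. For $b\in B_0$ we have $\varphi_{f'}(b)=T(b,\varphi_f(b))\in C'$, and thus $(C',f')\in\cP$. Since $f'=f$ outside $LA$, we get $\rho(f,f')\leq\ep$.

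Next we compare $C'$ with $C$. Let $b\in B_0$ and $c\in C$. Suppose first that $\lambda(b)>0$. Then $b\in sA$ for some $s\in F^m$. For $h\in F$ we have $hs\in L$, and so $\kappa(hb)=k(hs)=(sk)(h)$. The point
\[
c^*=\bigl(1-\lambda(b)\bigr)c+\lambda(b)\,sk
\]
lies in $C$, because $C$ is convex and invariant, and
\[
T(b,c)(h)-c^*(h)=\bigl(\lambda(hb)-\lambda(b)\bigr)\bigl(\kappa(hb)-c(h)\bigr)\qquad(h\in F).
\]
If $\lambda(b)=0$, the same identity holds with $c^*=c$. In both cases \eqref{eq:slow} and the choice of $F$ give $D(T(b,c),c^*)\leq2\ep$. The closed $2\ep$-neighborhood of $C$ is convex, so it contains $C'$. Conversely, since $\nu(LA)<1$ for $\nu\in\cM$, some $b\in B_0$ has $\lambda(b)=0$. For this $b$, each $c\in C$ is within $2\ep$ of $T(b,c)\in C'$. Hence $D_{\mathrm H}(C,C')\leq2\ep$.

Finally, let $b\in B_0$ and $c\in C$. If $gb\in A$, then $\lambda(hgb)=1$ and $\kappa(hgb)=k(h)$ for all $h\in F$. So $gT(b,c)=T(gb,gc)$ agrees with $k$ on $F$, and its distance to $k$ is less than $\ep$. By \eqref{eq:large} the remaining elements $g$ have total $p$-mass at most $\ep$. Thus the function
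\[
z\longmapsto\sum_gp(g)\,D(gz,k)
\]
is at most $2\ep$ at every point $T(b,c)$. It is continuous and convex, so it is at most $2\ep$ on $C'$.
\end{proof}

\subsection{Generic models}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
For $z\in Z$ and $r>0$, let $\cU(z,r)$ be the set of $(C,f)\in\cP$ for which at least one of the following holds:
\begin{itemize}
\item $C$ is disjoint from the compact set $\{k\in Z_\cS:D(k,z)\leq r\}$;
\item $z$ is $2r$-attracting for $C$.
\end{itemize}
Both conditions are open. If $(C,f)$ fails the first one, take $k\in C\cap Z_\cS$ with $D(k,z)\leq r$. For every small $\ep\leq r/3$, the pair $(C',f')$ of Lemma~\ref{lem:key} then satisfies the second one. Hence $\cU(z,r)$ is open and dense.

Write $f^{(n)}$ for the $n$-th coordinate of $f$. For a Borel set $P\subset B$ and $r>0$, let $\cV(P,r)$ be the set of $(C,f)\in\cP$ such that
\[
\sup_{\nu\in\cM}\int_B|f^{(n)}-\one_P|\,d\nu<r\quad\text{for some } n.
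\]
This set is open. Given $(C,f)\in\cP$ and $n$, let $f'$ be obtained from $f$ by replacing $f^{(n)}$ with $\one_P$. Let $C'$ consist of those $z\in Z$ for which there is $c\in C$ with $z(h)_j=c(h)_j$ for all $h\in\Gamma$ and all $j\neq n$. Then $(C',f')\in\cV(P,r)$, and both $D_{\mathrm H}(C,C')$ and $\rho(f,f')$ are at most $2^{-n}$. Hence $\cV(P,r)$ is dense.

Let $z$ range over a countable dense subset of $Z$, let $P$ range over a countable family of Borel sets separating the points of $B$, and let $r$ range over the positive rationals. By Lemma~\ref{lem:complete} and Baire's theorem, some $(C,f)$ belongs to all the corresponding sets $\cU(z,r)$ and $\cV(P,r)$. The set $Y=C\cap Z_\cS$ is compact and invariant. By (a) and equivariance, $\varphi_f(b)\in Y$ for almost every $b$.

To see that $Y$ is a boundary, let $k\in Y$, let $\eta\in\pr(Y)$, and let $r>0$ be rational. Choose $z$ in the dense set with $D(k,z)\leq r$. The first alternative in the definition of $\cU(z,r)$ fails, so $z$ is $2r$-attracting for $C$, and $k$ is $3r$-attracting. Integrating against $\eta$, we find $g\in\Gamma$ with
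\[
\int_YD(gc,k)\,d\eta(c)<3r.
\]
As $r$ is arbitrary, $\delta_k$ lies in the closure of the orbit of $\eta$.

For each $P$ in the separating family, a sequence of coordinates of $f$ converges to $\one_P$ almost everywhere. So $f$, and hence $\varphi_f$, is injective on an invariant conull Borel set. By the Lusin--Souslin theorem, $\varphi_f$ is an isomorphism from $(B,\nu)$ to $(Y,(\varphi_f)_*\nu)$ for every $\nu\in\cM$.
\end{proof}

Recall that an action on a compact space is \emph{topologically free} if $\fix(g)$ has empty interior for every $g\neq e$.

\begin{cor}\label{cor:cube}
Suppose that $\Gamma$ is non-trivial and that (b) holds for $\cS=\{\{e\}\}$. Then the boundary $Y$ of Theorem~\ref{thm:construction} is topologically free and homeomorphic to the Hilbert cube.
\end{cor}

\begin{proof}
Here (a) is automatic and $Y=C$. Let $g\neq e$. By (b) there is a $\{g\}$-wandering set that is not null, so $g$ acts non-trivially on $C$. Suppose $g$ fixes pointwise a neighborhood of some $c\in C$. For any $c'\in C$ it then fixes $(1-t)c+tc'$ for small $t>0$, and hence it fixes $c'$. This contradiction proves topological freeness.

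The set $C$ is infinite dimensional, since otherwise its relative boundary would be a proper non-empty closed invariant subset. By Keller's theorem \cite{Kel}, an infinite dimensional compact convex subset of $\ell^2$ is homeomorphic to the Hilbert cube, and $Z$ embeds affinely in $\ell^2$.
\end{proof}

\subsection{An intrinsic criterion}

\begin{thm}\label{thm:criterion}
For a non-trivial non-singular action $\Gamma\acts(B,\nu)$ the following are equivalent.
\begin{enumerate}
\item[(i)] The action has a boundary model.
\item[(ii)] Whenever $E\subset\Gamma$ is finite and some $E$-wandering Borel set has positive measure, there is an $E$-wandering $\ep$-large set for every $\ep>0$.
\end{enumerate}
\end{thm}

\begin{proof}
(i)$\implies$(ii). We may assume that $B$ is a metrizable boundary, necessarily with more than one point. A point of an $E$-wandering set is moved by every element of $E$. So Corollary~\ref{cor:small} applies, with $\beta_b=\delta_b$.

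(ii)$\implies$(i). For finite $E\subset\Gamma$ let $M(E)=\{b:E\cap\Gamma_b=\emptyset\}$. This set is the union of the $E$-wandering sets $\bigcap_{g\in E}(P_g\setminus g^{-1}P_g)$, where the $P_g$ range over a countable algebra of Borel sets that separates points. Thus an $E$-wandering set of positive measure exists if and only if $\nu(M(E))>0$. Put
\[
\cS=\{H\in\Sub(\Gamma):\nu(M(E))>0\text{ for every finite }E\subset\Gamma\setminus H\}.
\]
This set is closed and invariant. It contains $\Gamma_b$ for every $b$ outside the union of those $M(E)$ that are null, which gives (a). To obtain (b), it remains to show that the sets in (ii) can be taken to have small measure.

First, the points with infinite orbit have positive measure. Otherwise, averaging $\nu$ over the finite orbits would give an invariant probability measure $\nu'$ equivalent to $\nu$. Since the action is non-trivial, (ii) provides some $g$ and a $\{g\}$-wandering $\frac13$-large set $A$. Invariance would give both $\nu'(A)\leq\frac12$ and $\nu'(A)\geq\frac23$.

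Now let $\nu(M(E))>0$, let $\ep>0$, and fix an integer $n>1/\ep$. Take an $E$-wandering $\frac12$-large set $A_0$. Finitely many translates of $A_0$ cover almost all of $B$, so $A_0$ meets almost every infinite orbit in an infinite set. As $\Gamma$ is countable, there are $t_1,\dots,t_n\in\Gamma$ such that, for all $b$ in a set of positive measure, $t_1b,\dots,t_nb$ are distinct points of $A_0$. Every such $b$ lies in $M(E')$, where
\[
E'=\{t_i^{-1}t_j:i\neq j\}\cup\bigcup_{i=1}^nt_i^{-1}Et_i.
\]
By (ii) there is an $E'$-wandering $\ep$-large set $A'$. The sets $t_iA'$ are $E$-wandering, $\ep$-large and pairwise disjoint, so one of them has measure at most $1/n<\ep$. Now apply Theorem~\ref{thm:construction}.
\end{proof}

\section{Poisson boundaries and $C^*$-simplicity}

For amenable actions, large wandering sets are supplied by the boundary $X_\Gamma$ of Lemma~\ref{lem:metrizable}, and only a condition on stabilizers remains.

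\begin{thm}\label{thm:poisson}
Let $(B,\nu)$ be the Poisson boundary of a generating measure on $\Gamma$. Then $(B,\nu)$ has a boundary model if and only if $\Gamma_b$ contains a member of $\cA_\Gamma$ for almost every $b\in B$.

If $\Gamma$ is non-amenable, the same holds for every Zimmer-amenable action $\Gamma\acts(B,\nu)$.
\end{thm}

\begin{proof}
The condition is necessary because every boundary is a factor of $\partial_F\Gamma$. Conversely, suppose that it holds.

If $\Gamma$ is amenable, then $\cA_\Gamma=\{\Gamma\}$, so $\Gamma$ acts trivially on the Poisson boundary. By ergodicity the latter is a single point, which is a boundary.

If $\Gamma$ is non-amenable, then $X_\Gamma$ has more than one point. By Section~\ref{sec:poisson-prelim} there is an equivariant measurable map $\beta\colon B\to\pr(X_\Gamma)$. Each $H\in\cA_\Gamma$ is the stabilizer of a point of $X_\Gamma$. So Corollary~\ref{cor:small} gives condition (b) of Theorem~\ref{thm:construction} for $\cS=\cA_\Gamma$ and $\cM=\{\nu\}$, while (a) is our assumption.
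\end{proof}

\begin{cor}\label{cor:simple}
If $\Gamma$ is $C^*$-simple, then the Poisson boundary of every generating measure on $\Gamma$ has a boundary model. If moreover $\Gamma$ is non-trivial, then every Zimmer-amenable action of $\Gamma$ has a topologically free boundary model on the Hilbert cube.
\end{cor}

\begin{proof}
By (B3) we have $\cA_\Gamma=\{\{e\}\}$, and $\Gamma$ is non-amenable unless it is trivial. Apply Theorem~\ref{thm:poisson}, whose proof verifies the hypothesis of Corollary~\ref{cor:cube}.
\end{proof}

\begin{thm}\label{thm:characterization}
Let $N$ be the hyper-FC-center of $\Gamma$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma/N$ is $C^*$-simple.
\item[(ii)] For every generating $\mu\in\pr(\Gamma)$, the Poisson boundary $\Pi_\mu$ has a boundary model.
\item[(iii)] For every symmetric generating $\mu\in\pr(\Gamma)$ of finite entropy, $\Pi_\mu$ has a boundary model.
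\end{enumerate}
\end{thm}

\begin{proof}
By (B1), the groups $\Gamma$ and $\Gamma/N$ have the same boundaries. So every member of $\cA_\Gamma$ contains $N$, and by (B3) condition (i) says that $\cA_\Gamma=\{N\}$.

Assume (i). By Theorem~\ref{thm:EK}, almost every point of $\Pi_\mu$ is fixed by $N$, so (ii) follows from Theorem~\ref{thm:poisson}. Clearly (ii) implies (iii).

Assume (iii), and take the measure $\mu$ of Theorem~\ref{thm:EK} for which almost every stabilizer equals $N$. By Theorem~\ref{thm:poisson}, some member of $\cA_\Gamma$ is contained in $N$, and hence equals $N$. Since $N$ is normal and $\cA_\Gamma$ is minimal, $\cA_\Gamma=\{N\}$.
\end{proof}

\begin{example}
Le Boudec \cite{LB} constructed finitely generated groups that have trivial amenable radical but are not $C^*$-simple. Such a group acts faithfully on a topological boundary \cite{Fum}. Nevertheless, by Theorem~\ref{thm:characterization} it carries a symmetric random walk of finite entropy whose Poisson boundary has no boundary model.
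\end{example}

\begin{example}
Corollary~\ref{cor:simple} does not extend to all factors of the Poisson boundary. Map $\mathbb F_2$ onto the amenable icc group $\Lambda=(\mathbb Z/2\mathbb Z)\wr\mathbb Z$. By Theorem~\ref{thm:EK}, some generating measure on $\Lambda$ has a non-trivial Poisson boundary $(B,\nu)$. This is a factor of the Poisson boundary of any generating lift of that measure to $\mathbb F_2$. In a boundary model of $\mathbb F_2\acts(B,\nu)$ the measure would have full support, so the action would factor through $\Lambda$. But every boundary of $\Lambda$ is a point.
\end{example}

\section{Further applications}

We conclude with two refinements of the models and two consequences for topological boundaries.

\subsection{A common model for amenable stationary actions}

\begin{thm}\label{thm:universal}
Let $\Gamma$ be non-trivial and $C^*$-simple, and let $\mu\in\pr(\Gamma)$ be generating. There is a topologically free boundary action of $\Gamma$ on the Hilbert cube that is a model of every Zimmer-amenable $\mu$-stationary action.
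\end{thm}

\begin{proof}
Let $Z$ be as in Section~\ref{sec:space}, let $B=\pr(X_\Gamma)\times Z$, and let $\cM$ be the set of all $\mu$-stationary measures on this compact space. An amenable $\mu$-stationary action maps equivariantly to $\pr(X_\Gamma)$, and it embeds in $Z$ by $\varphi_f$ for any Borel injection $f$ into $Q$. So it is isomorphic to $(B,\nu)$ for some $\nu\in\cM$. By Corollary~\ref{cor:cube}, it suffices to check (b) for $\cS=\{\{e\}\}$.

Put $\sigma_n=\frac1n\sum_{j=1}^n\mu^j$. We claim that $\max_g\sigma_n(g)\to0$. Otherwise, along a subsequence, suitable right translates of $\sigma_n$ converge pointwise to a non-zero summable function $v\geq0$. Since $\|\mu*\sigma_n-\sigma_n\|_1\leq2/n$, we have $\mu*v=v$. As $v$ attains its maximum and $\mu$ is generating, $v$ is constant. This is impossible on an infinite group.

Let $E\subset\Gamma\setminus\{e\}$ be finite and let $\delta>0$. Choose $n$ with $\max_g\sigma_n(g)<\delta$, and a finite set $K\subset\Gamma$ with $\sigma_n(K)>1-\delta$. The action on $X_\Gamma$ is free, so there is a non-empty open set $U\subset X_\Gamma$ that is wandering for $(E\cup KK^{-1})\setminus\{e\}$. For each $x\in X_\Gamma$, at most one $g\in K$ satisfies $gx\in U$. Hence every $\mu$-stationary $\eta\in\pr(X_\Gamma)$ satisfies
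\[
\eta(U)=\int_{X_\Gamma}\sigma_n(\{g:gx\in U\})\,d\eta(x)\leq2\delta.
\]
Let $\beta\colon B\to\pr(X_\Gamma)$ be the first projection. The measures $\eta_\nu$, $\nu\in\cM$, are $\mu$-stationary. So Proposition~\ref{prop:threshold} gives an $E$-wandering set $A$ that is $\ep$-large for all $\ep>0$ and has $\sup_{\nu\in\cM}\nu(A)\leq4\delta$.
\end{proof}

\subsection{Free models on the Cantor set}
One can pass to zero-dimensional models by an almost one-to-one extension, in the way Zucker \cite{Zuc} does for minimal models of measure preserving actions.

\begin{prop}
A non-trivial action that has a boundary model has one on the Cantor set. If the action is essentially free, this model can be chosen free.
\end{prop}

\begin{proof}
Let $(Y,\nu)$ be a boundary model. By minimality $\nu$ has full support. Let $\cO$ be a countable invariant family of open subsets of $Y$ with $\nu$-null topological boundaries, which contains a basis. The set $Y_0=Y\setminus\bigcup_{O\in\cO}\partial O$ is invariant and conull. Let $Y'\subset Y\times\{0,1\}^{\cO}$ be the closure of the graph of the equivariant map $Y_0\ni y\mapsto(\one_O(y))_{O\in\cO}$.

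For $(y,\omega)\in Y'$ we have $\omega_O=1$ if $y\in O$, and $\omega_O=0$ if $y\notin\overline O$. It follows that $\omega$ determines $y$, so $Y'$ is zero-dimensional. It also follows that over each $y\in Y_0$ there is a single point $y'\in Y'$, so $Y'$ is a model of $(Y,\nu)$. Given $\eta\in\pr(Y')$ and $y\in Y_0$, choose $g_n$ such that the projections of $g_n\eta$ converge to $\delta_y$. Then $g_n\eta\to\delta_{y'}$. The points $y'$ are dense, so $Y'$ is a boundary. It has no isolated points, and so it is a Cantor set.

Suppose now that the action is essentially free, and let $g\neq e$. Cover $Y\setminus\fix(g)$ by $\{g\}$-wandering open sets $V_1,V_2,\dots$ with null boundaries, and define inductively
\[
R_n=\bigcup_{j<n}(gW_j\cup g^{-1}W_j),\qquad W_n=V_n\setminus\overline{R_n}.
\]
These open sets have null boundaries, and $V_n\subset W_n\cup R_n\cup\partial R_n$. So $O_g=\bigcup_nW_n$ is $\{g\}$-wandering, and the union $O_g\cup gO_g\cup g^{-1}O_g$ is conull, hence dense. This union is disjoint from $\partial O_g$, so we may assume that $O_g\in\cO$ for all $g\neq e$. The union then contains $Y_0$. Consequently every $(y,\omega)\in Y'$ satisfies $\omega_O=1$ and $\omega_{gO}=0$ for some $O\in\{O_g,gO_g,g^{-1}O_g\}$, since this is a closed condition that holds over $Y_0$. Such a point is not fixed by $g$.
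\end{proof}

\subsection{Stabilizers of boundary points}
Following Bekka and Kalantar \cite{BK}, a subgroup is \emph{weakly parabolic} if it fixes a probability measure on a topologically free boundary.

\begin{cor}\label{cor:stabilizers}
A subgroup $H\leq\Gamma$ is weakly parabolic if and only if it is the stabilizer of a point in a topologically free metrizable boundary. In particular, every amenable subgroup of a $C^*$-simple group is such a stabilizer.
\end{cor}

\begin{proof}
We may assume that $\Gamma$ is non-trivial. Suppose that $H$ fixes $\eta\in\pr(X)$, where $X$ is a topologically free boundary. Give $B=\Gamma/H$ a probability measure of full support, and let $\beta_{gH}=g\eta$. Each finite subset of $\Gamma\setminus\{e\}$ is disjoint from the stabilizer of some point of $X$. By Corollaries~\ref{cor:small} and~\ref{cor:cube}, the set $\Gamma/H$ embeds equivariantly in a topologically free metrizable boundary. The converse is clear. For the last assertion, an amenable subgroup fixes a probability measure on $\partial_F\Gamma$, where the action is free by (B3).
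\end{proof}

\subsection{Stationary measures on the Furstenberg boundary}

\begin{cor}\label{cor:nonunique}
Let $\Gamma$ be non-amenable and let $\mu\in\pr(\Gamma)$ be generating. Then some metrizable boundary of $\Gamma$ carries continuum many mutually singular $\mu$-stationary measures, and so does $\partial_F\Gamma$.
\end{cor}

\begin{proof}
Let $\eta$ be a $\mu$-stationary measure on $X_\Gamma$. Take $B=X_\Gamma\times[0,1]$, with the trivial action on the interval, and put
\[
\cM=\{\eta\times\delta_t:t\in[0,1]\},\qquad\cS=\cA_\Gamma,\qquad\beta_{(x,t)}=\delta_x.
\]
Condition (a) of Theorem~\ref{thm:construction} is clear, and (b) follows from Corollary~\ref{cor:small}. The images of the measures $\eta\times\delta_t$ in the resulting boundary $Y$ are stationary and mutually singular. Stationary measures lift along factor maps \cite[Proposition 4.2]{HK}, and their lifts to $\partial_F\Gamma$ remain mutually singular.
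\end{proof}

\end{document}
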